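# 2-d Landau Hamiltonian with Two-cosine Periodic Potential: Degeneracy of Bloch Eigenvalues and Cantor Spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study an electron in the plane, subject to a constant magnetic field $B$ and a periodic potential $\lambda W$, where $W$ is a sum of two cosines with independent wave vectors. For every $\lambda$ outside a set of Hausdorff dimension zero, we show that the whole spectrum is a Cantor set for all but countably many $B$. This confirms the prediction of Azbel and Hofstadter for the continuum model at almost every value of the parameters, with no smallness assumption. The proof compares two facts about the Bloch eigenvalues at zero quasi-momentum and rational flux:

- If the spectrum fails to be Cantor for uncountably many fields, then many of these eigenvalues are super-exponentially close.
- Analytic continuation to weak coupling shows that this happens only for a zero-dimensional set of $\lambda$.

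## 1. Introduction and main results

Consider, on $L^2(\mathbb R^2)$, the magnetic Schrödinger operator
$$H_B+V,\qquad H_B=\Big(-i\partial_1+\frac B2x_2\Big)^2+\Big(-i\partial_2-\frac B2x_1\Big)^2,\tag{1}$$
under the following assumptions:

- the field $B>0$ is constant;
- $\gamma_1,\gamma_2\in\mathbb R^2$ are fixed wave vectors with $\gamma_1\wedge\gamma_2>0$;
- $V(x)=\sum_{n\in\mathbb Z^2}\hat V_ne^{i(n_1\gamma_1+n_2\gamma_2)\cdot x}$ is a real trigonometric polynomial with $V(-x)=V(x)$.

The number of flux quanta through a period cell is $1/\alpha$, where
$$\alpha=\alpha(B):=\frac{\gamma_1\wedge\gamma_2}{2\pi B}.$$
We call $B$ *commensurate* if $\alpha\in\mathbb Q$, and *incommensurate* otherwise. Let $\Sigma(B,V)$ be the spectrum of (1). A *Cantor set* is a non-empty closed subset of $\mathbb R$ with empty interior and no isolated point.

### 1.1. Cantor spectrum for the two-cosine potential

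Fix non-zero real numbers $a_1,a_2$, and let
$$W(x):=2a_1\cos(\gamma_1\cdot x)+2a_2\cos(\gamma_2\cdot x).$$

**Theorem 1.** *There is a set $\mathcal N\subset\mathbb R$ of Hausdorff dimension zero such that, for every $\lambda\in\mathbb R\setminus\mathcal N$, the spectrum $\Sigma(B,\lambda W)$ is a Cantor set for all but countably many $B>0$.*

**Remark 1.1.** Some exceptions are necessary. If $\lambda=0$, or if $B$ is commensurate, the spectrum is a locally finite union of intervals and points. We do not prove that these are the only exceptions, and the proof does not decide whether a given non-zero $\lambda$ belongs to $\mathcal N$.

We recall what was known. Azbel [Az] and Hofstadter [Ho] predicted that a Bloch electron has Cantor spectrum at irrational flux. Most rigorous work concerns one-band approximations of (1), above all the almost Mathieu operator. For that operator the prediction became the Ten Martini Problem, which Avila–Jitomirskaya [AJ] solved after contributions including [BS, CEY, Pu].

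For general one-frequency Schrödinger operators on $\ell^2(\mathbb Z)$, Cantor spectrum is known at positive Lyapunov exponent [GS, GJY2, HSY, WX], for Type I operators [GJY1], and for typical potentials [LYZ, WX]. It can fail for particular analytic potentials, by examples of Argentieri–Avila reported in [GJY2]. Magnetic quantum graphs which reduce exactly to a discrete model are treated in [BGP, BHJ].

Much less is known about (1) itself; see the discussions in [Gr, HP]. Helffer–Sjöstrand [HS] found Cantor structure in parts of the spectrum, under square symmetry and in asymptotic regimes where a single band can be isolated. They need all partial quotients of the flux to be large, which is a condition of measure zero. To our knowledge, Theorem 1 is the first result for (1) that covers the whole spectrum, couplings of arbitrary size, and a set of fields of full measure.

The proof starts from the exact quantization of the linear change of variables that separates the cyclotron motion from the guiding centre. This turns (1) into a harmonic oscillator coupled to a rotation algebra. We replace the Lyapunov exponent by a regularized Fuglede–Kadison determinant, which at rational flux is a Ronkin function (see [PR]).

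Several ideas come from earlier work. Integer slopes, and the comparison with an affine continuation from complex phases, come from Avila's global theory [Av]. Proposition 1 is the analogue of the density of domination in [AJS]. Analyticity in the coupling at rational flux was used by Bellissard–Simon [BS]. Lemma 5.2 is a form of the gap results of van Mouche [vM] and Choi–Elliott–Yui [CEY]. We prove the versions we need.

### 1.2. Further potentials and examples

Theorem 1 is the case $V_0=0$ of the next statement.

**Theorem 2.** *Let $V_0$ be a real even trigonometric polynomial as in (1). Then Theorem 1 holds with $\lambda W$ replaced by $\lambda W+\lambda^2V_0$.*

*Consequently, if $\mathcal V$ is a finite-dimensional space of such polynomials and $W\in\mathcal V$, then $\Sigma(B,V)$ is a Cantor set for Lebesgue a.e. $(B,V)\in(0,\infty)\times\mathcal V$.*

For example, Theorem 1 applies to the square potential $\lambda(\cos x_1+\cos x_2)$. Theorem 2 applies to the three-beam potential
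$$c_1\cos(\gamma_1\cdot x)+c_2\cos(\gamma_2\cdot x)+c_3\cos((\gamma_1+\gamma_2)\cdot x)$$
for a.e. $(c_1,c_2,c_3)$.

Section 2 contains the preliminaries. Section 3 states an abstract theorem, valid for every even $V$, and develops the tools for it. Its proof is in Section 4. Theorems 1 and 2 are deduced in Section 5. The Appendix proves a density result used in Section 3.

Throughout, $c,C>0$ denote constants that may change from line to line and do not depend on $n,p,q$. We write $\langle\cdot\rangle_k$ for the mean over $k$ in a real period cell, and similarly for other variables.

## 2. Classical motion and quantum Hamiltonian

### 2.1. Cyclotron motion and guiding centre

Put
$$\Pi_1=-i\partial_1+\tfrac B2x_2,\quad \Pi_2=-i\partial_2-\tfrac B2x_1,\quad X_1=x_1+\Pi_2/B,\quad X_2=x_2-\Pi_1/B.$$
Then $[\Pi_1,\Pi_2]=iB$, $[X_1,X_2]=-i/B$ and $[\Pi_i,X_j]=0$. The corresponding classical change of variables is linear, so it is implemented exactly by a unitary map $L^2(\mathbb R^2)\to\mathfrak h\otimes L^2(\mathbb R)$; see [Fo]. Here $\mathfrak h$ has the Hermite basis $(e_l)_{l\ge0}$, and $H_B$ acts on $\mathfrak h$ alone, by $H_Be_l=B(2l+1)e_l$. Moreover,
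$$e^{i\gamma_j\cdot x}=T_j\otimes U_j,\qquad T_j=e^{i\gamma_j\cdot(x-X)},\quad U_j=e^{i\gamma_j\cdot X},\qquad U_1U_2=e^{2\pi i\alpha}U_2U_1 .$$

Write $T^n=T_1^{n_1}T_2^{n_2}$ and $U^n=U_1^{n_1}U_2^{n_2}$. The matrix elements of $T^n$ are Laguerre functions [Fo]. With $s=|n_1\gamma_1+n_2\gamma_2|^2/2B$, $s_j=|\gamma_j|^2/2B$ and $r\ge0$,
$$|\langle e_{l+r},T^ne_l\rangle|=\sqrt{\tfrac{l!}{(l+r)!}}\;s^{r/2}e^{-s/2}|L_l^{(r)}(s)|,\qquad \langle e_l,T_je_l\rangle=e^{-s_j/2}L_l(s_j).\tag{2}$$

The unitaries $U_1,U_2$ generate the rotation algebra $\mathcal A_\alpha$, with faithful trace $\tau(U^n)=\delta_{n,0}$. Let $\mathcal T=\mathrm{Tr}_{\mathfrak h}\otimes\tau$. This is $2\pi/B$ times the trace per unit area on $L^2(\mathbb R^2)$.

For $k\in\mathbb C^2$, let $V_k=\sum_n\hat V_ne^{in\cdot k}\,T^n\otimes U^n$. It is multiplication by a complex translate of $V$. For $E\in\mathbb C$ and $y\in\mathbb R^2$, set
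$$K=K(E,y,B):=(V_{iy}-E)H_B^{-1},\qquad\text{so that}\quad 1+K=(H_B+V_{iy}-E)H_B^{-1}.$$
We call $(E,y,B)$ *regular* if $1+K$ is invertible. The following properties will be used repeatedly.

- **(R1)** The regular set is open, and $\|(1+K)^{-1}\|$ is locally bounded on it.
- **(R2)** $(E,0,B)$ is regular if and only if $E\notin\Sigma(B,V)$. For $y=0$ and bounded non-real $E$, we have $\|(1+K)^{-1}\|\le C/|\mathrm{Im}\,E|$.
- **(R3)** For real $E$, $(E,y,B)$ is regular if and only if $(E,-y,B)$ is.
- **(R4)** An open interval that meets $\Sigma(B_0,V)$ meets $\Sigma(B,V)$ for all $B$ near $B_0$.

For (R1), note that $K$ is a Laurent polynomial in $U_1,U_2$ whose coefficients are Hilbert–Schmidt operators on $\mathfrak h$, continuous in $(E,y,B)$. The norm of such a polynomial with matrix coefficients is continuous in $\alpha$ [El, Ri]. Hence the spectra of $(1+K)^*(1+K)$ and $(1+K)(1+K)^*$ vary continuously. Properties (R2) and (R3) follow from $V_k^*=V_{\bar k}$, and (R4) from strong resolvent continuity in $B$.

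### 2.2. Commensurate fields

Let $\alpha=p/q$ in lowest terms. On $\ell^2(\mathbb Z/q\mathbb Z)$, put $(u_1f)(j)=f(j+1)$ and $(u_2f)(j)=e^{2\pi ijp/q}f(j)$. The Bloch operators are
$$H(k):=H_B+\sum_n\hat V_ne^{in\cdot k}\,T^n\otimes u_1^{n_1}u_2^{n_2}\quad\text{on }\mathfrak h\otimes\mathbb C^q,\qquad k\in\mathbb C^2.$$
They have compact resolvent. The point $(E,y,B)$ is regular if and only if $H(k+iy)-E$ is invertible for all real $k$. For real $k$, let $E_1(k)\le E_2(k)\le\cdots$ be the eigenvalues of $H(k)$, with multiplicity.

With $\simeq$ denoting unitary equivalence,
$$H(k)^*=H(\bar k),\qquad H(k+2\pi n/q)\simeq H(k)\ \ (n\in\mathbb Z^2),\qquad H(-k)\simeq H(k).\tag{3}$$
For the second relation, conjugate by monomials in $u_1,u_2$. For the third, conjugate by $e_l\otimes f(j)\mapsto(-1)^le_l\otimes f(-j)$, which inverts each $T_j$ and $u_j$, and use $\hat V_{-n}=\hat V_n$. Also $\|H(k)-H(k')\|\le C|k-k'|$ when the imaginary parts are bounded.

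Finally, the regularized determinant
$$D(E,k):=\det\nolimits_2\big((H(k)-E)H_B^{-1}\big)$$
is entire and $2\pi/q$-periodic in $k_1$ and $k_2$. Its zeros in $E$ are the eigenvalues of $H(k)$, with multiplicity.

## 3. Non-Cantor spectrum and degeneracy of eigenvalues

### 3.1. An abstract theorem on degeneracy

**Theorem 3.** *Let $V$ be as in (1). There is a countable set $\mathcal E_V\subset(0,\infty)$, containing the commensurate fields, with the following property. Suppose that $B_0\notin\mathcal E_V$ and that $\Sigma(B_0,V)$ is not a Cantor set. Then there are $c,C>0$ such that, whenever $\alpha(B)=p/q$ in lowest terms with*
$$q\ge C,\qquad|\alpha(B_0)-p/q|\le q^{-2},\tag{4}$$
*at least $cq$ indices $i$ satisfy*
$$E_{i+1}(0)\le C,\qquad E_{i+1}(0)-E_i(0)\le\exp(-cq^{6/5}).$$

What matters in the application is that $6/5>1$.

### 3.2. Dependence of the determinant on the field

At a regular point, put $S=K+K^*+K^*K$, so that $1+S=(1+K)^*(1+K)$. Define
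$$R(E,y,B):=\tfrac12\,\mathcal T\big(\ln(1+S)-S+K^*K\big).$$
For commensurate $B$, this reads
$$R(E,y,B)=\frac1q\big\langle\ln|D(E,k+iy)|\big\rangle_k .\tag{5}$$
For such $B$ we use (5) to define $R$ at all $(E,y)$. Since $\ln|D|$ is plurisubharmonic, $R$ is then convex in $y$.

**Lemma 3.1.** *Let $(E,y)$ lie in a bounded set, let $I\subset(0,\infty)$ be a compact interval, and let $0<\eta\le\frac12$. Assume that $\|(1+K)^{-1}\|\le1/\eta$ for $B\in I$. Then for each $n\ge1$ there is a function $R_n$ of $B$, holomorphic for $\mathrm{Re}\,B\in I$, $|\mathrm{Im}\,B|<c/n$, such that*
$$|R_n|\le\eta^{-2}e^{Cn}\ \text{ on this set},\qquad|R-R_n|\le C\eta^{-2}e^{-c\eta n}\ \text{ on }I.$$
*The constants are uniform in $(E,y,\eta)$, and $R_n$ is continuous in these parameters.*

*Proof.* The spectrum of $S$ lies in $[\eta^2-1,C]$. The function $\phi(s)=(\ln(1+s)-s)/s^2$ is holomorphic and $O(|\ln\eta|)$ inside the Bernstein ellipse of this interval with parameter $1+c\eta$. Let $\phi_n$ be its Chebyshev series truncated at degree $n$. Then $|\phi-\phi_n|\le C\eta^{-2}e^{-c\eta n}$ on the interval, and the moduli of the coefficients of $\phi_n$ add up to at most $\eta^{-2}e^{Cn}$. Set
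$$R_n=\tfrac12\mathcal T\big(S^2\phi_n(S)+K^*K\big).$$
The bound on $R-R_n$ follows from $\mathcal T(S^2)\le C$.

It remains to continue in $B$ the trace of a word of length $j$ in $K$ and $K^*$, where $2\le j\le2n+4$. By Mehler's formula, $H_B^{-1}$ has the kernel
$$e^{-iBx\wedge x'/2}\,g(B|x-x'|^2),\qquad g(s)=\int_0^\infty\frac{e^{-\frac s4\coth t}}{4\pi\sinh t}\,dt .$$
The function $g$ is holomorphic for $\mathrm{Re}\,s>0$, and $|g(s)|\le Ce^{-\mathrm{Re}\,s/4}(1+|\ln\mathrm{Re}\,s|)$. The trace of the word is
$$\frac{2\pi}B\Big\langle\int\prod_{l=1}^jf_l(x^l)\,g(Br_l^2)\,e^{-iBx^l\wedge x^{l+1}/2}\,dx^2\cdots dx^j\Big\rangle_{x^1}.$$
Here $x^{j+1}=x^1$, $r_l=|x^l-x^{l+1}|$, and the $f_l$ are bounded periodic functions independent of $B$.

Since the polygon $x^1,\dots,x^j$ is closed, $|\sum_lx^l\wedge x^{l+1}|\le(\sum_lr_l)^2\le j\sum_lr_l^2$. So for $|\mathrm{Im}\,B|\le\mathrm{Re}\,B/(4j)$, the integrand is at most $\prod_lG(x^l-x^{l+1})$, where $G(x)=Ce^{-c|x|^2}(1+|\ln|x||)$. The integral is therefore holomorphic in $B$, and bounded by $\|G\|_2^2\|G\|_1^{j-2}\le C^j$. $\square$

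**Lemma 3.2.** *On the regular set, $R$ is continuous, harmonic in $E$, and locally affine in $y$. Its gradient $w=\nabla_yR$ lies in $\mathbb Z^2$ and is locally constant in $(E,y,B)$.*

*Proof.* Continuity follows from (R1) and Lemma 3.1. For commensurate $B$, the integrand in (5) is pluriharmonic near a regular point. So $R$ is harmonic in $E$ and affine in $y$. Up to sign, $\partial_{y_j}R$ is the winding number of $D$ as $k_j$ runs through one period $2\pi/q$, which is an integer. These properties pass to all $B$ by continuity. $\square$

We call a function $\Psi$ *tame at $B_0$* if, for some $b>0$ and all $n\ge1$, there are holomorphic functions $\Psi_n$ on $\{|\mathrm{Re}\,B-B_0|<b,\ |\mathrm{Im}\,B|<c/n\}$ with
$$|\Psi_n|\le e^{Cn},\qquad|\Psi-\Psi_n|\le Ce^{-cn^{3/4}}\ \text{ on }(B_0-b,B_0+b).$$
Sums and products of tame functions are tame. The next lemma is the classical passage from holomorphic approximation to Gevrey bounds.

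**Lemma 3.3.** *A tame function $\Psi$ is smooth near $B_0$. If its zeros accumulate at $B_0$, then*
$$|\Psi(B)|\le C\exp(-c|B-B_0|^{-3/5})\quad\text{near }B_0 .$$
*In particular, $|\Psi(B)|\le\exp(-cq^{6/5})$ under (4).*

*Proof.* Decrease $b$ slightly, and let $f_n=\Psi_{n+1}-\Psi_n$. The two-constants theorem on half-discs of radius $c/n$ gives
$$\ln|f_n(B)|\le C-cn^{3/4}+Cn^2|\mathrm{Im}\,B|.$$
Thus $|f_n|\le Ce^{-cn^{3/4}}$ for $|\mathrm{Im}\,B|\le cn^{-5/4}$. By Cauchy's estimates, $\Psi=\Psi_1+\sum f_n$ is smooth, and
$$\frac{|\Psi^{(j)}|}{j!}\le C\sum_{n\ge1}(Cn^{5/4})^je^{-cn^{3/4}}\le C^{j+1}j^{5j/3}.$$
If the zeros accumulate at $B_0$, all derivatives vanish there. Taylor's formula then gives $|\Psi(B)|\le C(C|B-B_0|j^{5/3})^j$ for every $j$. Take $j=\lfloor c|B-B_0|^{-3/5}\rfloor$. $\square$

### 3.3. The determinant on a spectral interval

Let $Y=(-1,1)^2$. The proof of the following proposition is given in the Appendix.

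**Proposition 1.** *Let $B$ be incommensurate. Every open interval contains an open interval $I'$ such that, for each $E\in I'$, the point $(E,y,B)$ is regular for a dense set of $y\in Y$.*

At regular points, define
$$\ell_y(E,B):=R(E,y,B)-w(E,y,B)\cdot y .$$
This is the value at the origin of the affine function that agrees with $R(E,\cdot,B)$ near $y$.

**Proposition 2.** *Let $B$ be incommensurate, and suppose that $\Sigma(B,V)$ contains an interval. Then there are $y\in\mathbb Q^2$ and an open interval $J\subset\Sigma(B,V)$ with rational endpoints such that $(E,y,B)$ is regular for all $E\in\bar J$, and*
$$\lim_{\eta\downarrow0}R(E+i\eta,0,B)=\ell_y(E,B)\quad\text{uniformly for }E\in\bar J.\tag{6}$$

*Proof.* Take $I'\subset\Sigma(B,V)$ as in Proposition 1, and fix $E\in I'$. Let $z_n\to E$ in $\mathbb C$, and let $B_n\to B$ be commensurate. By Lemma 3.2, the convex functions $R(z_n,\cdot,B_n)$ converge to $R(E,\cdot,B)$ on the dense set of regular $y$. Hence they converge locally uniformly on $Y$ to a convex function $R_E$ [Ro, Theorem 10.8]. This limit does not depend on the sequences.

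Define $u(E)=R(E,0,B)$ for $\mathrm{Im}\,E>0$, and $u(E)=R_E(0)$ for $E\in I'$. Then $u$ is continuous. Indeed, given $z_n\to E\in I'$, choose commensurate $B_n\to B$ with $|u(z_n)-R(z_n,0,B_n)|<1/n$, and apply the previous paragraph.

The function $R_E$ is locally affine with integer gradient on a dense open set. Near $y=0$ its gradients are bounded, so only finitely many occur. Two supporting affine functions with the same gradient coincide. Thus, near $0$, $R_E$ is the maximum of finitely many affine functions. On a smaller neighbourhood, only those equal to $R_E(0)$ at the origin contribute. Consequently $u(E)=\ell_y(E,B)$ for all small regular $y$.

It follows that $I'$ is covered by the countably many sets
$$\{E\in I':(E,y,B)\text{ is regular and }u(E)=\ell_y(E,B)\},\qquad y\in\mathbb Q^2.$$
Each is relatively closed in an open set. By Baire's theorem, one of them contains an interval. The continuity of $u$ gives (6). $\square$

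## 4. Flatness in the field and proof of Theorem 3

We sort the incommensurate fields with non-Cantor spectrum into countably many classes.

- $\mathcal B_{J,y}$ consists of the fields for which the conclusion of Proposition 2 holds with the given $J$ and $y$.
- $\mathcal B_J$, for an open interval $J$ with rational endpoints, consists of the fields for which $\Sigma(B,V)\cap\bar J$ is a single point, lying in the open middle third of $J$.

Every such field belongs to at least one class. Let $\mathcal E_V$ consist of the commensurate fields and the isolated points of each class. This set is countable, and a field $B_0$ as in Theorem 3 is an accumulation point of a class containing it.

We write $\varepsilon_q=\exp(-cq^{6/5})$, where $c$ may decrease from line to line.

### 4.1. The case of an interval

Suppose that $B_0$ is an accumulation point of $\mathcal B_{J,y}$ and belongs to it, with $J=(E_-,E_+)$. By (R2), $y\ne0$. Write $y=t_0m$ with $m\in\mathbb Z^2$ and $t_0>0$. By (R1) and (R3), a neighbourhood of $\bar J\times\{\pm y\}\times\{B_0\}$ consists of regular points.

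**Step 1: a tame function that vanishes on $\mathcal B_{J,y}$.** Put
$$\varphi(E)=\exp\big(-(E-E_-)^{-3}-(E_+-E)^{-3}\big),\qquad d(s)=(s-E_-)(E_+-s).$$
Choose $\kappa>0$ so small that $|\varphi(s+i\eta)|\le e^{-c\,d(s)^{-3}}$ for $s\in J$ and $|\eta|\le2\kappa d(s)$. Let $\vartheta$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $\eta\ge0$, set
$$\chi(s+i\eta)=\vartheta\Big(\frac{\eta}{\kappa d(s)}\Big)\int_0^\eta\mathrm{Re}\,\varphi(s+it)\,dt\quad\text{if }s\in J,$$
and $\chi=0$ if $s\notin J$.

The integral is the imaginary part of a primitive of $\varphi$, so it is harmonic. Hence $\Delta\chi$ is supported where $\eta$ is comparable to $d(s)$, and $|\Delta\chi|\le Ce^{-c\eta^{-3}}$. On $J$ we have $\chi=0$ and $\partial_\eta\chi=\varphi$. Let $u$ be harmonic in the upper half-plane and continuous up to $\bar J$. Green's formula, applied to $u(\cdot+i\epsilon)$ with $\epsilon\downarrow0$, gives
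$$\int_J\varphi u\,dE=-\iint_{\mathrm{Im}\,E>0}u\,\Delta\chi .\tag{7}$$

For $B$ near $B_0$, define
$$\Psi(B):=-\iint_{\mathrm{Im}\,E>0}R(E,0,B)\,\Delta\chi-\int_J\varphi(E)\,\ell_y(E,B)\,dE .$$
Both terms are tame by Lemma 3.1. For the first, we use (R2) and
$$\int_0^Ce^{-c\eta^{-3}}\eta^{-2}e^{-c\eta n}\,d\eta\le Ce^{-cn^{3/4}}.$$
By (6) and (7), $\Psi$ vanishes on $\mathcal B_{J,y}$ near $B_0$. From now on, let $B$ satisfy (4). Lemma 3.3 gives
$$|\Psi(B)|\le\varepsilon_q.\tag{8}$$

**Step 2: the zeros in the direction $m$ are almost real.** The function $\zeta\mapsto D(E,k+\zeta m)$ is $2\pi/q$-periodic. It has no zero on the lines $\mathrm{Im}\,\zeta=\pm t_0$ when $(E,k)$ lies in a complex neighbourhood $\Omega$ of $\bar J\times\mathbb R^2$ of fixed width. Let $\zeta_1,\dots,\zeta_\nu$ be its zeros between these lines, modulo the period.

By Jensen's formula, the function
$$t\mapsto\tfrac1q\big\langle\ln|D(E,k+(s+it)m)|\big\rangle_s$$
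is piecewise affine, and its slope increases by $1$ at each $\mathrm{Im}\,\zeta_j$. Its mean over real $k$ is $R(E,tm,B)$. Therefore $\nu=(w(E,y,B)-w(E,-y,B))\cdot m$, which is independent of $q$ by Lemma 3.2, and
$$R(E,0,B)-\ell_y(E,B)=\Big\langle\sum_j(\mathrm{Im}\,\zeta_j(E,k))_+\Big\rangle_k .$$
In particular, $R(\cdot,0,B)$ is continuous near $\bar J$. So (7) yields
$$\Psi(B)=\int_J\varphi(E)\Big\langle\sum_j(\mathrm{Im}\,\zeta_j(E,k))_+\Big\rangle_kdE.\tag{9}$$
We have $\nu\ge1$. Otherwise $J$ would miss $\Sigma(B,V)$, contrary to (R4).

Fix a compact interval $J'\subset J$. We claim that
$$|\mathrm{Im}\,\zeta_j(E,0)|\le\varepsilon_q\qquad\text{for all }E\in J'\text{ and all }j.\tag{10}$$
By (3), these zeros are symmetric under conjugation. So it suffices to consider a zero $\zeta$ with $t=\mathrm{Im}\,\zeta>0$. The polynomial
$$P(z;E,k)=\prod_{j=1}^\nu\big(z-e^{-iq\zeta_j(E,k)}\big)$$
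has coefficients that are holomorphic on $\Omega$ and bounded by $e^{Cq}$. Let $z=e^{-iq\zeta}$. If the real point $(E',k)$ is within distance $r$ of $(E,0)$, Cauchy's estimate gives $|P(z;E',k)|\le e^{Cq}r$.

Take $r=e^{-C'q}t^\nu$ with $C'$ large. Then $P(\cdot\,;E',k)$ has a root within $t/2$ of $z$. This root has modulus at least $e^{qt}-t/2\ge e^{qt/2}$, so some $\mathrm{Im}\,\zeta_j(E',k)$ is at least $t/2$. Now (8) and (9) give $cr^3t\le\varepsilon_q$, that is, $t^{3\nu+1}\le e^{Cq}\varepsilon_q$. Since $6/5>1$, this proves (10).

**Step 3: inversion symmetry forces degeneracy.** Fix a compact interval $J''$ in the interior of $J'$. Suppose that $E_*\in J''$ is a simple eigenvalue of $H(0)$, at distance at least $\delta$ from the other eigenvalues, where $0<\delta<\mathrm{dist}(J'',\partial J')$.

Take $t=c\delta<t_0$, with $c$ so small that $\|H(itm)-H(0)\|<\delta/2$. Then $H(itm)$ has exactly one eigenvalue $E$ in the disc $|E-E_*|<\delta/2$. By (3),
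$$H(itm)^*=H(-itm)\simeq H(itm).$$
So $\bar E$ is also an eigenvalue, and $E$ must be real. Thus $E\in J'$ and $D(E,itm)=0$, and (10) gives $\delta\le\varepsilon_q$. We conclude that every eigenvalue of $H(0)$ in $J''$ is within $\varepsilon_q$ of another one, counting multiplicity.

It remains to count them. Let $E\in J'$. Since $\nu\ge1$, periodicity and (10) give a zero of $D(E,\zeta m)$ with $|\zeta|\le C/q$. As $H(0)$ is self-adjoint and $\|H(\zeta m)-H(0)\|\le C/q$, the point $E$ lies within $C/q$ of the spectrum of $H(0)$. Hence $J''$ contains at least $cq$ eigenvalues. This proves Theorem 3 in the present case.

### 4.2. The case of an isolated point

Suppose now that $B_0$ is an accumulation point of $\mathcal B_J$ and belongs to it. By (R1), (R2) and (R4), for $B$ near $B_0$ the set $\Sigma(B,V)\cap\bar J$ is non-empty and lies in the middle third of $J$.

Let $\chi$ be smooth, supported in the open disc with diameter $J$, and equal to $1$ near the closed middle third of $J$. For $j=0,1,2$, put
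$$M_j(B)=\frac1{2\pi}\iint R(E,0,B)\,\Delta(\chi E^j).$$
Only regular points contribute, so the $M_j$ are tame by Lemma 3.1. So is $\Psi:=M_0M_2-M_1^2$. For commensurate $B$, formula (5) gives
$$M_j=\frac1q\Big\langle\sum_{E_i(k)\in J}E_i(k)^j\Big\rangle_k,\qquad\Psi=\frac{M_0}q\Big\langle\sum_{E_i(k)\in J}\Big(E_i(k)-\frac{M_1}{M_0}\Big)^2\Big\rangle_k .$$
The set of indices in these sums does not depend on $k$, and it has $qM_0\ge1$ elements. Under (4), smoothness gives $M_0(B_0)\ge1/q-C/q^2>0$. So there are at least $cq$ such indices.

When commensurate fields approach a point of $\mathcal B_J$, their spectrum in $J$ shrinks to a point, by (R1). Hence $\Psi$ vanishes on $\mathcal B_J$ near $B_0$, and Lemma 3.3 gives $\Psi(B)\le\varepsilon_q$ under (4).

The $E_i(k)$ are uniformly Lipschitz in $k\in\mathbb R^2$. Integrating over a disc of radius $c|E_i(0)-M_1/M_0|$ about $k=0$, we obtain
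$$|E_i(0)-M_1/M_0|^4\le Cq\varepsilon_q$$
for each of the indices above. These eigenvalues are therefore all within $\varepsilon_q$ of one another. Theorem 3 is proved. $\square$

## 5. Proof of Theorems 1 and 2

Let $V^\lambda=\lambda W+\lambda^2V_0$. Constants only shift the spectrum, so we may assume that $V_0$ has mean zero. For commensurate $B$ and $\lambda\in\mathbb C$, let $H^\lambda$ be the Bloch operator $H(0)$ with potential $V^\lambda$.

**Lemma 5.1.** *For every integer $M\ge1$ there is an integer $N\ge M^2$ such that $H^\lambda$ has no eigenvalue on the line $\mathrm{Re}\,E=2BN$, for all commensurate $B\in[1/M,M]$ and all $|\lambda|\le4M$.*

*Proof.* Let $\Lambda=|H_B-2BN|^{-1/2}$. On that line, $|\Lambda^2(H_B-E)|\ge1$. So it suffices to have $\|\Lambda(H^\lambda-H_B)\Lambda\|<1$. For this we show that $\|\Lambda T^n\Lambda\|\to0$ as $N\to\infty$, for each $n\ne0$ and uniformly in $B$.

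Restricting $\Lambda$ to the levels $|l-N|\le L$ changes this norm by $O(L^{-1/2})$. For fixed $r$, Fejér's formula [Sz, Theorem 8.22.1] gives $L_l^{(r)}(s)=O(l^{r/2-1/4})$, locally uniformly in $s>0$. By (2), the remaining $(2L+1)^2$ matrix elements are $O_L(N^{-1/4})$. Let $N\to\infty$ and then $L\to\infty$. $\square$

The discriminant of a matrix with eigenvalues $\mu_i$ is $\mathrm{Disc}=\prod_{i<j}(\mu_i-\mu_j)^2$.

**Lemma 5.2.** *Let $q\ge3$ be odd, and let $b_1,b_2$ lie in a compact subset of $\mathbb R\setminus\{0\}$. Then $h=b_1(u_1+u_1^*)+b_2(u_2+u_2^*)$ satisfies $\mathrm{Disc}(h)\ge e^{-Cq^2}$.*

*Proof.* By scaling we may take $b_1=1$. Let $Q(E)=\det(E-h)$. It suffices to show that $|Q'(E)|\ge e^{-Cq}$ at each eigenvalue $E$. Introduce the transfer matrices
$$S_j=\begin{pmatrix}E-2b_2\cos(2\pi jp/q)&-1\\1&0\end{pmatrix},\qquad A_n(j)=S_{j+n-1}\cdots S_j .$$

Up to sign, the off-diagonal entries of $A_q(j)$ are principal minors of $E-h$ of order $q-1$. These are diagonal entries of the adjugate of $E-h$, which has norm $|Q'(E)|$. Since $E$ is a periodic eigenvalue, $A_q(j)$ has trace $2$ and determinant $1$. Hence $\|A_q(j)-I\|\le2|Q'(E)|$.

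Write $q=2n-1$. Since $A_q(j)=A_{n-1}(j+n)A_n(j)$, we get
$$\|A_n(j)-A_{n-1}(j+n)^{-1}\|\le e^{Cq}|Q'(E)|\qquad\text{for all }j .$$
View the lower-left entries as trigonometric polynomials in $2\pi jp/q$. That of $A_n(j)$ has degree $n-1$, with extreme coefficients of modulus $|b_2|^{n-1}$. That of $A_{n-1}(j+n)^{-1}$ has degree $n-2$. The frequencies $-(n-1),\dots,n-1$ are distinct modulo $q$. Taking the discrete Fourier coefficient of order $n-1$ gives $|b_2|^{n-1}\le e^{Cq}|Q'(E)|$. $\square$

**The exceptional couplings.** Fix integers $M,M'\ge1$, and take $N$ from Lemma 5.1. By (2), the compression of $W$ to the $l$-th Landau level at $k=0$ is
$$h_l=b_{1,l}(u_1+u_1^*)+b_{2,l}(u_2+u_2^*),\qquad b_{j,l}=a_je^{-s_j/2}L_l(s_j).$$
Call $p/q$ *admissible* if $q\ge3$ is odd, the corresponding $B$ lies in $[1/M,M]$, and $|b_{j,l}|\ge1/M'$ for $j=1,2$ and $l<N$. There are at most $Cq$ admissible fractions with denominator $q$.

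Fix one of them. By Lemma 5.1, for $|\lambda|\le4M$ the operator $H^\lambda$ has exactly $Nq$ eigenvalues $\mu_i$ in $\mathrm{Re}\,E<2BN$, counted with algebraic multiplicity. They are bounded by $C$. Thus
$$\mathcal D(\lambda)=\prod_{i<j\le Nq}(\mu_i-\mu_j)^2$$
is holomorphic and bounded by $e^{Cq^2}$.

For real $\lambda\to0$, these eigenvalues are $B(2l+1)+\lambda\mu+O(\lambda^2)$, where $l<N$ and $\mu$ runs over the eigenvalues of $h_l$. Hence $f(\lambda)=\lambda^{-Nq(q-1)}\mathcal D(\lambda)$ is holomorphic, and
$$f(0)=\prod_{l<N}\mathrm{Disc}(h_l)\prod_{l<l'<N}\big(2B(l'-l)\big)^{2q^2}\ge e^{-Cq^2}$$
by Lemma 5.2. The maximum principle gives $|f|\le e^{Cq^2}$ for $|\lambda|\le4M$.

By Jensen's formula, $f$ has at most $Cq^2$ zeros $\lambda_i$ in $|\lambda|\le2M$. Dividing them out and applying Harnack's inequality, we obtain
$$|f(\lambda)|\ge e^{-Cq^2}\prod_i|\lambda-\lambda_i|\qquad\text{for }|\lambda|\le M.$$
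Therefore the set
$$Z_{p/q}=\{\lambda\in[-M,M]:|f(\lambda)|<\exp(-q^{21/10})\}$$
is covered, for large $q$, by $Cq^2$ intervals of length $\exp(-cq^{1/10})$.

Let $\mathcal N_{M,M'}$ be the set of $\lambda$ that belong to $Z_{p/q}$ for infinitely many admissible fractions. Since $\sum_qq^3\exp(-c\sigma q^{1/10})<\infty$ for every $\sigma>0$, this set has Hausdorff dimension zero. So does
$$\mathcal N:=\{0\}\cup\bigcup_{M,M'}\mathcal N_{M,M'}.$$

**Conclusion.** Let $\lambda\notin\mathcal N$. Exclude the fields in $\mathcal E_{V^\lambda}$, and the countably many fields at which some $b_{j,l}$ vanishes. Suppose that $\Sigma(B_0,V^\lambda)$ is not a Cantor set for one of the remaining fields $B_0$.

Choose $M$ larger than $|\lambda|$, $B_0$, $1/B_0$ and the constant $C$ of Theorem 3. Consecutive convergents of $\alpha(B_0)$ have coprime denominators, so infinitely many convergents have odd $q$. If $M'$ is large, all but finitely many of these are admissible and satisfy (4).

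For such a fraction, the $cq$ close pairs given by Theorem 3 lie below $M<2BN$, so they occur in $\mathcal D(\lambda)$. Thus, for large $q$,
$$|f(\lambda)|\le e^{Cq^2}\exp(-cq^{11/5})<\exp(-q^{21/10}).$$
This means that $\lambda\in\mathcal N_{M,M'}$, a contradiction. Theorem 1 and the first part of Theorem 2 are proved.

For the second part, note that the condition that $\Sigma(B,V)$ meets a given open interval is open in $(B,V)$, as in (R4). The Cantor property can be expressed through countably many such conditions, so it defines a Borel set. By the first part and Fubini's theorem, there is $\lambda\ne0$ such that $\Sigma(B,\lambda W+\lambda^2V_0)$ is a Cantor set for a.e. $(B,V_0)\in(0,\infty)\times\mathcal V$. The map $V_0\mapsto\lambda W+\lambda^2V_0$ is an affine bijection of $\mathcal V$, and the claim follows. $\square$

## Appendix A. Proof of Proposition 1

Let $\alpha$ be irrational. Let $\mathsf a_n$, $n\in\mathbb Z^2$, be $N\times N$ matrices with $\|\mathsf a_n\|\le Ce^{-3(|n_1|+|n_2|)}$. For $y\in Y$ and $t>0$, put
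$$\mathsf a^y=\sum_ne^{-n\cdot y}\mathsf a_n\otimes U^n,\qquad F_t(y)=\mathcal T\ln(|\mathsf a^y|^2+t),\qquad F(y)=\lim_{t\downarrow0}F_t(y).$$

**Lemma A.1.** *If $F$ is finite at one point of $Y$, then $\mathsf a^y$ is invertible for a dense set of $y\in Y$.*

*Proof.* For $z=x+iy_2$, let $A(z)$ be the operator on $\ell^2(\mathbb Z,\mathbb C^N)$ obtained from $\mathsf a^0$ by replacing $U_1$ with the shift $f(j)\mapsto f(j+1)$ and $U_2$ with multiplication by $e^{i(z+2\pi j\alpha)}$. For a $2$-Lipschitz weight $\theta:\mathbb Z\to\mathbb R$, set $A(z,\theta)=e^\theta A(z)e^{-\theta}$. The entries of these operators decay exponentially away from the diagonal, uniformly in $z$ and $\theta$. For the linear weight $\theta_0(j)=y_1j$, the operator $A(z,\theta_0)$ is the image of $\mathsf a^y$ in a representation of $M_N(\mathcal A_\alpha)$. This representation is faithful, because the algebra is simple.

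Let $P_n$ be the projection on the sites $-n\le j<n$. On its range, define
$$G_n(z,\theta)=P_nA(z,\theta)^*A(z,\theta)P_n,\qquad v_n(z,\theta)=\frac1{2n}\ln\det G_n(z,\theta).$$

**Step 1: three properties of $v_n$.** The last two amount to a Szegő theorem for the Fuglede–Kadison determinant; compare [LT].

(a) By the Cauchy–Binet formula, $\det G_n$ is a sum of terms $|g(z)|^2e^{L(\theta)}$, with $g$ holomorphic and $L$ linear. So $v_n$ is subharmonic in $z$ and convex in $\theta$. For the same reason, $\langle v_n(x+iy_2,\theta_0)\rangle_x$ is convex in $y$.

(b) Let $Z=A(z,\theta_0)^*A(z,\theta_0)+t$. Jensen's inequality, applied to the eigenvectors of $P_nZP_n$, gives $\ln\det(G_n+t)\ge\mathrm{tr}(P_n\ln Z)$. Averaging over $x$ and letting $t\downarrow0$, we get
$$\langle v_n(x+iy_2,\theta_0)\rangle_x\ge F(y).$$

(c) Let $\theta_\rho(j)=y_1j+\rho|j|$, with $|\rho|$ small. Then, uniformly in $x$,
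$$\frac1{2n}\ln\det\big(G_n(z,\theta_\rho)+t\big)\longrightarrow\frac{F_t(y_1+\rho,y_2)+F_t(y_1-\rho,y_2)}2 .$$
Indeed, the weight is linear on each half-line. By exponential decay, $\mathrm{tr}\,G_n^l$ is, up to $O_l(1)$, the sum of two Birkhoff sums of length $n$ of continuous functions over the rotation by $2\pi\alpha$. Unique ergodicity gives the convergence of all moments. The claim follows by approximating $\ln(\cdot+t)$ with polynomials.

By (b) and (c) with $\rho=0$, the means in (a) converge to $F$. So $F$ is convex, and being finite at one point, it is finite on $Y$. Moreover, for fixed $y_1$, the functions $\psi_n(z)=v_n(z,\theta_0)$ are uniformly bounded above. On each horizontal line they have mean at least $F$ and supremum at most $F+o(1)$. Hence they converge in $L^1_{\rm loc}$ to $\psi(z)=F(y_1,\mathrm{Im}\,z)$.

**Step 2: a lower bound on whole lines.** Let $\delta_n(y_2)=\sup_x(\psi-\psi_n)_+(x+iy_2)$. Let $\psi_n^r(z)$ be the mean of $\psi_n$ over the disc of radius $r$ about $z$, and let $\sigma_n$ be the Riesz measure of $\psi_n$. By $L^1_{\rm loc}$ convergence, the $\sigma_n$ have locally bounded mass, and $\psi_n^r\to\psi^r\ge\psi$ locally uniformly. Also,
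$$\psi_n^r(z)-\psi_n(z)\le\int\ln^+\frac r{|z-\zeta|}\,d\sigma_n(\zeta)\le\int\ln^+\frac r{|y_2-\mathrm{Im}\,\zeta|}\,d\sigma_n(\zeta),$$
where we integrate over the cylinder $\mathbb C/2\pi\mathbb Z$. The right side does not depend on $x$, and its integral over a compact interval of $y_2$ is at most $Cr$.

Letting $n\to\infty$ and then $r\to0$, we find that $\delta_n\to0$ in $L^1_{\rm loc}$. By Fatou's lemma, $\liminf\delta_n(y_2)=0$ for a.e. $y_2$. Since $F$ is differentiable almost everywhere, there is a dense set of $y\in Y$ at which $F$ is differentiable and $\liminf\delta_n(y_2)=0$. Fix such a point.

**Step 3: a concave weight.** By differentiability, we can choose first $\rho>0$ and then $t>0$ such that the limit in (c) is less than $F(y)+\rho/10$. Then, for infinitely many $n$ and all $x$,
$$\frac1{2n}\ln\det\big(G_n(z,\theta_{\pm\rho})+t\big)\le F(y)+\frac\rho{10},\qquad v_n(z,\theta_0)\ge F(y)-\frac\rho{10}.$$
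Convexity in $\theta$ gives
$$v_n(z,\theta_{-\rho})\ge2v_n(z,\theta_0)-v_n(z,\theta_\rho)\ge F(y)-\frac{3\rho}{10}.$$
So $G=G_n(z,\theta_{-\rho})$ satisfies $\det G/\det(G+t)\ge e^{-\rho n}$. This ratio is the product of the numbers $\mu/(\mu+t)\le1$ over the eigenvalues $\mu$ of $G$. Hence $G\ge te^{-\rho n}$.

Write $A=A(z,\theta_0)$, and let $f\in\ell^2$. Apply the last inequality to $e^{-\rho|\cdot|}P_nf$. Since $A(z,\theta_{-\rho})$ is bounded, we obtain
$$|f(0)|^2\le Ce^{\rho n}\Big(\sum_je^{-2\rho|j|}|(Af)(j)|^2+\sum_{|j|\ge n}e^{-2\rho|j|}|f(j)|^2\Big).$$
This holds for all $x$, so it also holds with any other site in place of $0$. Summing over the sites gives
$$\|f\|^2\le Ce^{\rho n}\|Af\|^2+Ce^{-\rho n}\|f\|^2 .$$
Taking $n$ large, we see that $|\mathsf a^y|$ is invertible. The isometry $\mathsf a^y|\mathsf a^y|^{-1}$ is unitary, because $M_N(\mathcal A_\alpha)$ has a faithful finite trace. Thus $\mathsf a^y$ is invertible. $\square$

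**Proof of Proposition 1.** We may assume that the given interval $I$ is bounded. Let $E$ range over the disc with diameter $I$. Let $P$ be the projection on the first $N$ Landau levels, let $P^\perp=1-P$, and put $Z_k=H_B+V_k-E$. For $N$ large, $P^\perp Z_kP^\perp$ is invertible by a Neumann series, uniformly for $|\mathrm{Im}\,k_j|\le3$. The Schur complement
$$PZ_kP-PV_kP^\perp(P^\perp Z_kP^\perp)^{-1}P^\perp V_kP=\sum_ne^{in\cdot k}\,\mathsf a_n(E)\otimes U^n$$
is holomorphic in $(E,k)$ and bounded. So its coefficients satisfy the decay assumption above. Moreover, $\mathsf a^y(E)$ is invertible if and only if $(E,y,B)$ is regular.

The logarithm of the Fuglede–Kadison determinant of a holomorphic family is subharmonic [Br]. So $F(0)$ is subharmonic as a function of $E$. It is finite for non-real $E$ by (R2). Since a segment is not polar, it is finite at some $E_0\in I$.

By Lemma A.1, $(E_0,y_0,B)$ is regular for some $y_0\in Y$. By (R1), $(E,y_0,B)$ remains regular for $E$ in an open interval $I'\subset I$. For each such $E$, $F(y_0)$ is finite, and Lemma A.1 gives the conclusion. $\square$
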